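# Contact Anosov flows with $C^2$ splitting are algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benoist, Foulon and Labourie classified the contact Anosov flows whose stable and unstable bundles are $C^\infty$. We prove that $C^2$ suffices, with no pinching assumption. The exponent 2 cannot be lowered. The main step is one-sided: if the weak stable bundle of an exact Hamiltonian Anosov flow is $C^2$, then it is $C^\infty$.

## 1. Introduction

Let $\varphi_t$ be a smooth ($C^\infty$) Anosov flow on a closed connected manifold $M$, with generator $X$ and splitting $TM=\mathbb RX\oplus E^s\oplus E^u$. Put
$$H=\mathbb RX\oplus E^s,\qquad N=TM/H,\qquad n=\dim E^u,$$
and let $\mathcal W$ be the weak stable foliation, tangent to $H$.

Call the flow *exact Hamiltonian* if there is a smooth 1-form $\alpha$ such that $\omega=d\alpha$ has kernel exactly $\mathbb RX$. Then $\dim M=2n+1$. The flow is *contact* if moreover $\alpha(X)=1$. The exact Hamiltonian class includes all Anosov flows on regular energy levels in cotangent bundles, and it is closed under smooth time changes.

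### Known results

Following work of Kanai [Ka] and Feres–Katok [FK], Benoist, Foulon and Labourie proved the following.

**Theorem [BFL].** *Let $\varphi_t$ be a contact Anosov flow with $\dim M\ge5$ and with $E^s,E^u$ of class $C^\infty$. Then there is a smooth closed 1-form $\eta$ with $1+\eta(X)>0$ such that the flow of $X/(1+\eta(X))$, lifted to a finite cover, is smoothly conjugate to the geodesic flow of a closed negatively curved locally symmetric manifold.*

We call such a flow *algebraic*. It has long been expected that $C^2$ regularity should suffice. To my knowledge, the best previous results are these.

* In dimension three, $C^2$ suffices, by Hurder–Katok [HK] and Ghys [Gh].
* In higher dimensions, a sufficiently large finite degree of smoothness suffices. In Hasselblatt's bootstrap [Ha1], the degree depends on the ratios of the expansion and contraction rates.
* For uniformly quasiconformal flows there are rigidity theorems of Sadovskaya [Sa] and Fang [Fa].
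* For geodesic flows of negatively curved Riemannian manifolds, Hamenstädt [Ham] showed that a $C^2$ splitting forces the Liouville measure to have maximal entropy. The recent preprint [O] on Katok's entropy conjecture then gives local symmetry. That proof uses the geometry at infinity in negative curvature, and it does not treat general contact flows.

The recent bootstrap of Gogolev and Rodriguez Hertz [GRH] concerns conjugacies between pinched contact flows, rather than the splitting.

### New results

**Theorem 1.** *If the weak stable bundle of an exact Hamiltonian Anosov flow is $C^2$, then it is $C^\infty$.*

Nothing is assumed about the unstable bundle.

**Theorem 2.** *Let $\dim M\geq5$.*

1. *A contact Anosov flow with $C^2$ stable and unstable bundles is algebraic.*
2. *An exact Hamiltonian Anosov flow with $C^2$ weak stable and weak unstable bundles is, on a finite cover, smoothly orbit equivalent to the geodesic flow of a closed negatively curved locally symmetric manifold.*

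**Corollary 3.** *Let $Q$ be a closed reversible Finsler manifold of dimension at least three, with Anosov geodesic flow and $C^2$ stable bundle. Then the geodesic flow of a finite cover of $Q$ is smoothly conjugate to that of a negatively curved locally symmetric manifold. If $Q$ is Riemannian, it is locally symmetric.*

The corollary makes no assumption on the sign of the curvature.

The exponent 2 is sharp. For every $\varepsilon>0$, all metrics close enough to a hyperbolic metric have $C^{2-\varepsilon}$ splitting [Ha2]. We do not treat the endpoint class $C^{1,1}$.

Theorem 1 follows from the next two statements. An *intermediate foliation* is a foliation given locally by $C^2$ submersions, of codimension $q$ with $0<q<n$, whose tangent bundle contains $H$.

**Theorem 4.** *Let $\varphi_t$ be a transitive Anosov flow with $H$ of class $C^2$. Suppose that, for some periodic orbit, the spectral radius of the linearized return map is at least that of its inverse. Then $H$ is $C^\infty$, or there is an intermediate foliation.*

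**Theorem 5.** *An exact Hamiltonian Anosov flow has no intermediate foliation.*

Indeed, an exact Hamiltonian Anosov flow preserves a volume, so it is ergodic and transitive. Its return maps are symplectic, so the two spectral radii in Theorem 4 are equal.

### Method

The starting point is the idea used by Fang [Fa], building on [Sa]. One linearizes the dynamics on unstable leaves, transports the resulting structure by weak stable holonomy, and uses this transverse structure to gain smoothness. In [Fa], quasiconformality makes all unstable directions equally fast.

Here we keep only the translations in the *fastest* directions at one periodic orbit. Along those directions, $C^2$ already implies $C^\infty$. Their holonomy images either generate an intermediate foliation or span $N$ (§2). If they span, they do so quantitatively at every scale (§3), and a wave packet argument gains half a derivative (§4).

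Intermediate foliations are excluded in §5. The proof combines Bott's vanishing argument [Bo] with an integration by parts modelled on one for invariant forms in [BFL]. The integrals involved are of the Godbillon–Vey type studied in [HK, FoH].

We use the following standard facts [FiH, HPS]. The leaves of $\mathcal W$ are smooth, with locally uniform bounds on derivatives of each order. If the flow is transitive, every leaf is dense. Volume-preserving Anosov flows are ergodic. A smooth time change of an Anosov flow is Anosov, with the same weak bundles.

## 2. The fastest directions

In §§2–4 we assume the hypotheses of Theorem 4.

Let $p$ lie on the given periodic orbit, let $\Sigma$ be a smooth section through $p$, and let $f$ be the return map. The local unstable manifold of $f$ at $p$ is a smooth $n$-disc transverse to $H$. Let $A$ be the derivative of $f$ on this disc at $p$, and let $\mu>1$ be its spectral radius. Let $F\neq0$ be the real generalized eigenspace of $A$ for the eigenvalues of modulus $\mu$.

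By Sternberg's normal form theorem [St], the disc has smooth coordinates $x\in\mathbb R^n$ in which $f(x)=Ax+P(x)$, where $P$ is a polynomial with only resonant monomials. Over $\mathbb C$, each such monomial corresponds to a relation $\lambda_i=\lambda_{j_1}\cdots\lambda_{j_m}$, $m\ge2$, among the eigenvalues of $A$. Every factor on the right has modulus less than $\mu$, so $P$ does not depend on the $F$-coordinates. Hence $g=f^{-1}$ satisfies
$$g(x+v)=g(x)+Lv\qquad(v\in F),\qquad L=A^{-1}|_F. \tag{1}$$
The spectral radius of $L$ is $1/\mu$.

**Lemma 2.1.** *There is a ball $U$ about $0$ in this disc, with $g(U)\subset U$, on which the derivatives of every order of $x\mapsto H_x$ in the directions of $F$ exist and are continuous and bounded.*

*Proof.* Choose a smooth trivialized complement to the tangent bundle of the disc in $T\Sigma$. Along the disc, $H\cap T\Sigma$ is the graph of a $C^2$ matrix function $S(x)$ from this complement to the tangent space of the disc. Writing $Df=\begin{pmatrix}a&b\\0&c\end{pmatrix}$, invariance gives
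$$S(fx)=\bigl(a(x)S(x)+b(x)\bigr)c(x)^{-1}.$$
Thus $S(x)=\mathcal A(x)S(gx)+\mathcal B(x)$ with $\mathcal A,\mathcal B$ smooth. By the spectral hypothesis, the invertible operator $\mathcal A(0):Z\mapsto AZc(0)^{-1}$ has spectral radius at most $\mu^2$.

Differentiate twice along $F$ using (1), and put $T=D_F^2S-D_F^2S(0)$. We get
$$T(x)=\mathcal K(x)T(gx)+R(x),\qquad (\mathcal K(x)Z)(v,v')=\mathcal A(x)Z(Lv,Lv').$$
Here $R$ is an affine function of $S\circ g$ and $(D_FS)\circ g$ with smooth coefficients. So $R$ is $C^1$, and evaluating at $0$ gives $R(0)=0$. The operator $\mathcal K(0)$ is invertible, with spectral radius at most 1.

Choose Euclidean norms, a number $\sigma<1$ and a small ball $U$ such that $\|Dg\|\le\sigma^2$ and $\|\mathcal K\|\le\sigma^{-1}$ on $\overline U$. We claim that
$$T(x)=\sum_{j\ge0}\mathcal K(x)\mathcal K(gx)\cdots\mathcal K(g^{j-1}x)\,R(g^jx). \tag{2}$$

The $j$-th term is $O(\sigma^j|x|)$. So the difference $\delta$ of the two sides is continuous, vanishes at $0$, and satisfies $\delta(x)=\mathcal K(x)\delta(gx)$. Fix $x$ and put $e_m=\delta(g^mx)$. Then $e_m\to0$, and
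$$e_m=\mathcal K(0)e_{m+1}+r_m,\qquad r_m=O(\sigma^{2m}).$$
The sum $\sum_{j\geq 0}\mathcal K(0)^jr_{m+j}$ is $O(\sigma^{2m})$. Subtracting it from $e_m$ leaves a sequence $e'_m=\mathcal K(0)^{-m}e'_0$ that tends to zero. All eigenvalues of $\mathcal K(0)^{-1}$ have modulus at least 1, so $e'_0=0$. Therefore $e_m=O(\sigma^{2m})$, and $|\delta(x)|\le\sigma^{-m}|e_m|\to0$. This proves (2).

Suppose $S$ has bounded continuous $F$-derivatives up to order $l\ge2$. Then $R$ has them up to order $l-1$. For $0\le i\le l-1$, the $F$-derivatives of order $i$ of $R\circ g^j$ are $O(\sigma^{2j})$, by (1) and $R(0)=0$. Those of the product of operators in (2) are $O((1+j)^i\sigma^{-j})$. So (2) can be differentiated $l-1$ times along $F$, and $S$ has bounded continuous $F$-derivatives up to order $l+1$. Induction finishes the proof. ∎

A path $\gamma$ in a leaf of $\mathcal W$ from $z'$ to $z$ has a linear holonomy $\operatorname{hol}_\gamma:N_{z'}\to N_z$. We identify the tangent spaces of transversals with $N$. Define
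$$E_z=\operatorname{span}\{\operatorname{hol}_\gamma v:\ v\in F,\ \gamma\text{ a leafwise path from a point of }U\text{ to }z\}\subset N_z .$$

**Lemma 2.2.** *Either $E=N$, or there is an intermediate foliation.*

*Proof.* Holonomy maps between smooth transversals are $C^2$, because $H$ is. On a transversal, $E$ is therefore spanned by the locally defined $C^1$ vector fields $h_*v$, where $h$ is a holonomy map from an open subset of $U$ and $v\in F$. The set where $E$ has maximal rank is open and saturated by leaves. All leaves are dense, so $E$ has constant rank $l\geq 1$. Thus $E$ is a $C^1$ distribution on each transversal.

We show that $E|_U$ is invariant under translations in $F$. The map $g$ is a holonomy map, so it preserves $E|_U$. By (1),
$$E_{x+tv}=(D_xg^m)^{-1}E_{g^mx+tL^mv}\qquad(v\in F).$$
An invertible matrix $B$ acts on the Grassmannian with Lipschitz constant at most $C\|B\|\|B^{-1}\|$. Since $g^mx\to0$, we have $\|(D_xg^m)^{-1}\|\le C_\varepsilon(\mu+\varepsilon)^m$ for every $\varepsilon>0$. As $E$ is Lipschitz near $0$, it follows that
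$$\Bigl|\tfrac{d}{dt}\big|_{t=0}E_{x+tv}\Bigr|\le C_\varepsilon\,(\mu+\varepsilon)^m\,\sigma^{2m}\,(\mu^{-1}+\varepsilon)^m|v|.$$
For small $\varepsilon$ the right side tends to zero, which proves the invariance.

Near a point $z$ of a smooth transversal, choose a frame $(h_i)_*v_i$, $1\le i\le l$, of $E$. The local flows
$$\psi^i_t(w)=h_i\bigl(h_i^{-1}(w)+tv_i\bigr)$$
are $C^2$ in $(t,w)$, are tangent to $E$, and preserve $E$. Let $w$ range over a smooth disc through $z$ complementary to $E_z$. Then
$$(t_1,\dots,t_l,w)\mapsto\psi^1_{t_1}\circ\dots\circ\psi^l_{t_l}(w)$$
is a local $C^2$ diffeomorphism whose $t$-derivatives span $E$. The $w$-component of its inverse is a $C^2$ submersion with kernel $E$.

Compose this submersion with the $C^2$ projection along plaques of $\mathcal W$ onto the transversal. We obtain local $C^2$ submersions on $M$ whose kernel is the preimage of $E$ in $TM$. If $l<n$, they define an intermediate foliation. ∎

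It remains to show that $H$ is smooth when $E=N$. We assume $E=N$ in §§3–4.

## 3. Spanning at small scales

Fix a Riemannian metric on $M$, and fix finite atlases in which to measure derivatives.

**Lemma 3.1.** *There are positive constants $\varepsilon_0,C,C_1,C_2,\dots$ with the following property. Let $z\in M$, let $\zeta\in N_z^*$ be a unit covector, and let $0<r\le\frac12$. Then there are a smooth map $\iota:B(0,\varepsilon_0)\subset\mathbb R^n\to M$, a unit vector $v\in\mathbb R^n$, and a leafwise path $\gamma$ of length at most $r$ from $\iota(0)$ to $z$, such that:*

* *(a) for each $j$, the derivatives of $\iota$ of order at most $j$, and the derivatives of $H\circ\iota$ in the direction $v$ of order at most $j$, are bounded by $r^{-C_j}$;*
* *(b) the map $I:\mathbb R^n\to N_{\iota(0)}$ induced by $D\iota(0)$ is invertible, with $\|I^{-1}\|\le r^{-C}$ and $|\zeta(\operatorname{hol}_\gamma Iv)|\ge r^C$.*

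*Proof.* Since $E=N$, for each $(z,\zeta)$ there are $x\in U$, a unit vector $v\in F$, and a leafwise path $\gamma_0:[0,1]\to M$ from $x$ to $z$ with $\zeta(\operatorname{hol}_{\gamma_0}v)\ne0$. Lifting $\gamma_0$ to nearby leaves gives the same conclusion for nearby $(z,\zeta)$. By compactness of the unit sphere bundle of $N^*$, we can arrange that $x$ lies in a fixed compact subset of $U$, that $\gamma_0$ has bounded length, and that
$$|\zeta(\operatorname{hol}_{\gamma_0}v)|\ge c_0>0.$$

Put $\gamma_1(s)=\varphi_{\tau(s)}\gamma_0(s)$, where $\tau(1)=0$ and $-\tau'(s)$ is the $X$-component of $\gamma_0'(s)$. The path $\gamma_1$ is tangent to $E^s$, has bounded length, and joins $\varphi_{\tau_0}x$ to $z$, where $\tau_0=\tau(0)$ is bounded. Holonomy along an orbit segment is induced by $D\varphi_t$, and holonomy is invariant under leafwise homotopy. Hence $\operatorname{hol}_{\gamma_0}=\operatorname{hol}_{\gamma_1}\circ D\varphi_{\tau_0}$.

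Apply this construction at $\varphi_{-T}z$ to the normalization of $\zeta\circ D\varphi_T$, and set
$$\gamma=\varphi_T\circ\gamma_1,\qquad \iota(t)=\varphi_{T+\tau_0}(x+t).$$
The length of $\gamma$ decays exponentially in $T$. It is at most $r$ for $T=C'\log(1/r)$, with $C'$ a large constant. Moreover,
$$|\zeta(\operatorname{hol}_\gamma Iv)|=|(\zeta\circ D\varphi_T)(\operatorname{hol}_{\gamma_0}v)|\ge c_0|\zeta\circ D\varphi_T|.$$

Derivatives of a given order of a smooth flow on a compact manifold grow at most exponentially in $|t|$. This gives (b) and the bounds on $\iota$. Finally, $H_{\iota(t)}$ is the image of $H_{x+t}$ under the induced smooth flow on the Grassmann bundle of $M$. So Lemma 2.1 gives the rest of (a). ∎

## 4. Gaining half a derivative

### 4.1. Analytic tools

Write $\Delta_\lambda$ for a Littlewood–Paley projection to frequencies between $\lambda/2$ and $2\lambda$. A compactly supported $C^s$ function satisfies $\|\Delta_\lambda G\|_\infty=O(\lambda^{-s})$. Conversely, if $G$ is bounded and $|\Delta_\lambda G|=O(\lambda^{-s})$ on an open set, then $G$ is $C^{s'}$ there for every $s'<s$, with locally uniform bounds.

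**Lemma 4.1.** *Suppose $G(x,y)$ is uniformly $C^s$ in $x$, and each of its $y$-derivatives is bounded. Then every $\partial_y^jG$ is locally $C^{s'}$ in $(x,y)$ for all $s'<s$.*

*Proof.* Multiply by a cutoff, and take $\Delta_\lambda$ in all the variables. Split its multiplier into two pieces, on which the $x$-frequency and the $y$-frequency respectively are comparable to $\lambda$. This gives $\|\Delta_\lambda G\|_\infty=O(\lambda^{-s})$. Also $\|\partial_y^K\Delta_\lambda G\|_\infty\le C_K$ for every $K$. The Landau–Kolmogorov inequality in $y$ gives $\|\Delta_\lambda\partial_y^jG\|_\infty=O(\lambda^{-s(1-j/K)})$. Take $K$ large. ∎

**Lemma 4.2.** *Let $B_1\Subset B_2\Subset B_3$ be balls, and let $c$ be smooth on $B_3$. Suppose $Y\subset B_3$ comes within distance $\delta$ of every point of $B_2$. For each $K$, if $\delta$ is small enough in terms of $K$ and the balls, then*
$$\sup_{B_1}|c|\le C_K\Bigl(\sup_Y|c|+\delta^K\sup_{B_3}|D^Kc|\Bigr).$$

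*Proof.* Let $P$ be the Taylor polynomial of degree $K-1$ at $y\in B_1$, and let $B=\overline B(y,R\delta)$ with $R\geq1$. Equivalence of norms on polynomials gives
$$\sup_B|DP|\le C'_K(R\delta)^{-1}\sup_B|P|.$$
Every point of $B$ is within $2\delta$ of $Y\cap B$. Fixing $R\ge4C'_K$, we get $\sup_B|P|\le2\sup_{Y\cap B}|P|$. Taylor's estimate for $c-P$ on $B$ finishes the proof. ∎

Fix a noninteger $\theta>1$, and let $k=\lfloor\theta\rfloor$. For functions of $w$ near $0$, write $G_1\equiv G_2$ if
$$G_1(w)-G_2(w)=\text{a polynomial of degree at most }k+1\ +\ O(|w|^{\theta+1}).$$
The *constants* of this relation are the coefficients of the polynomial and the constant in the error term. Monomials of higher degree can be absorbed in the error.

**Lemma 4.3.** *Let $G$ be $C^\theta$ near $z$, and let $\Phi$ be both $C^\theta$ and $C^2$, with $\Phi(0)=z$. Then*
$$G(\Phi(w))\equiv DG(z)\Phi(w)+G\bigl(z+D\Phi(0)w\bigr).$$
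*If both norms of $\Phi$ on $B(0,1/\Lambda)$ are at most $\Lambda$, where $\Lambda\ge2$, this holds for $|w|\le\Lambda^{-C}$ with constants at most $\Lambda^C$. Here $C$ is independent of $\Phi$ and locally uniform in $z$.*

*Proof.* Translate so that $z=0$. Write $G=P+R$ and $\Phi=Q+R'$, where $P,Q$ are the Taylor polynomials of degree $k$. Since $R'=O(|w|^\theta)$,
$$P(\Phi(w))=P(Q(w))+DG(0)R'(w)+O(|w|^{\theta+1}).$$
Since $DR(e)=O(|e|^{\theta-1})$ and $\Phi(w)-D\Phi(0)w=O(|w|^2)$,
$$R(\Phi(w))=R(D\Phi(0)w)+O(|w|^{\theta+1}).$$
Add these identities, and substitute $R'=\Phi-Q$ and $R=G-P$. All the constants grow at most polynomially in $\Lambda$. ∎

### 4.2. Proof of Theorem 4

Let $\theta_*=\sup\{s:H\in C^s\}\ge2$, and suppose $\theta_*<\infty$. Fix a noninteger $\theta\in(\theta_*-\frac14,\theta_*)$. We show that $H$ is $C^s$ near every point, for all $s<\theta+\frac12$. This contradicts the definition of $\theta_*$.

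**Step 1: coordinates.** Choose smooth coordinates $(u,y)\in\mathbb R^n\times\mathbb R^{\dim H}$, centred at the given point, in which $H$ is the graph $du=S(u,y)\,dy$. The plaques of $\mathcal W$ are the graphs $u=h(x,y)$, where
$$h(x,0)=x,\qquad \partial_yh=S\circ\Psi,\qquad \Psi(x,y)=(h(x,y),y). \tag{3}$$
Solving (3) along rays in $y$ shows that $h$ is $C^2$, and is $C^s$ for all $s<\theta_*$. All its $y$-derivatives are bounded, by uniform smoothness of the leaves. By Lemma 4.1,
$$\partial_y^jh\in C^\theta\quad\text{for every }j. \tag{4}$$

The map $\Psi$ is a local diffeomorphism. Let $\pi$ be the $x$-component of its inverse. We shall shrink the neighbourhood of the origin finitely many times. All constants are uniform in the base points.

**Step 2: the singular part of $S$.** For $x_0$ near $0$, define
$$\Gamma(w,y)=\partial_yh(x_0+w,y)-\partial_uS(\Psi(x_0,y))\cdot h(x_0+w,y).$$
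This is a version of Alinhac's "good unknown" [Al]. Differentiating (3) in $x$ gives
$$(\partial_uS)\circ\Psi=(\partial_x\partial_yh)(\partial_xh)^{-1}.$$
By (4), *every $y$-derivative of $\Gamma$ is therefore uniformly bounded*.

We claim that for $z=\Psi(x_0,y)$, as functions of $e$,
$$S(z+e)\equiv\Gamma(D\pi(z)e,\,y). \tag{5}$$
Apply Lemma 4.3 to $S$ and $\Phi(w,w')=\Psi(x_0+w,y+w')$. This gives
$$\partial_yh(x_0+w,y+w')\equiv\partial_uS(z)\cdot h(x_0+w,y+w')+S\bigl(z+D\Psi(x_0,y)(w,w')\bigr).$$
For $G=h$ or $G=\partial_yh$, we have
$$G(x_0+w,y+w')-G(x_0+w,y)=\sum_iw'_i\int_0^1\partial_{y_i}G(x_0+w,y+sw')\,ds\equiv0,$$
because the integrals are $C^\theta$ by (4). Hence $S(z+D\Psi(x_0,y)(w,w'))\equiv\Gamma(w,y)$, which is (5).

**Step 3: good values of $y$.** Let $\xi\in\mathbb R^n$ satisfy $\lambda/2\le|\xi|\le2\lambda$. Given $y_1$ and a small $r$, apply Lemma 3.1 at $z=\Psi(x_0,y_1)$ to the normalization of the covector $\xi\cdot D\pi(z)$. The resulting short path stays in one plaque, so
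$$\iota(0)=\Psi(x_0,y'),\qquad |y'-y_1|\le Cr.$$
Call the points $y'$ obtained in this way *good*.

Put $J=D\pi(\iota(0))D\iota(0)$ and $\hat v=Jv/|Jv|$. Since $\pi$ is constant on plaques, $D\pi$ is invariant under holonomy within the chart. Lemma 3.1 thus gives
$$\|J^{\pm1}\|\le r^{-C},\qquad |\xi\cdot\hat v|\ge r^C\lambda,$$
after increasing $C$.

The map $\iota$ is smooth, so $\iota\equiv0$. Lemma 4.3 and (5) then give $S(\iota(t))\equiv\Gamma(Jt,y')$, that is,
$$\Gamma(w,y')\equiv S(\iota(J^{-1}w)).$$
This holds for $|w|\le r^C$ with constants at most $r^{-C}$. By Lemma 3.1(a), the right side has derivatives in the direction $\hat v$, up to order $k+2$, bounded by $r^{-C}$.

Apply Taylor's formula on lines parallel to $\hat v$, noting that $k+2>\theta+1$. We obtain a constant $C_*$, independent of $r$, $\lambda$, $\xi$ and the base points, with the following property.

> $(*)$ We have $|\xi\cdot\hat v|\ge r^{C_*}\lambda$. If $\rho\le r^{C_*}$, then on each chord of the ball $|w|\le\rho$ parallel to $\hat v$, the function $\Gamma(\cdot,y')$ is within $r^{-C_*}\rho^{\theta+1}$ of a polynomial in the signed distance from the midpoint. This polynomial has degree at most $k+1$ and coefficients at most $r^{-C_*}$.

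**Step 4: wave packets.** For large $\lambda$, define $\kappa$, $\rho$ and $r$ by
$$\kappa=\frac1{2(n+\theta+2)},\qquad \rho=\lambda^{\kappa-1},\qquad r^{-C_*}=\lambda^{\kappa/2},$$
and put $\epsilon_\lambda=\lambda^{\kappa/2}\rho^{\theta+1}$. Then $\rho\le r^{C_*}$ and $\rho|\xi\cdot\hat v|\ge\lambda^{\kappa/2}$.

Fix a smooth function $\chi$, compactly supported in the open unit ball and equal to 1 near $0$. Set
$$\langle G\rangle=\int G(\rho w)\chi(w)e^{-i\rho\,\xi\cdot w}\,dw,\qquad c(y)=\langle\Gamma(\cdot,y)\rangle.$$

At a good point $y'$, integrate first along lines parallel to $\hat v$ and use $(*)$. Repeated integration by parts shows that the polynomials contribute $O(\lambda^{-K})$ for every $K$. The errors contribute $O(\epsilon_\lambda)$. Thus $|c(y')|\le C\epsilon_\lambda$ at every good point.

The good points are $Cr$-dense, and $r$ is a fixed negative power of $\lambda$. By Step 2, each derivative of $c$ is bounded independently of $\lambda$, $\xi$ and $x_0$. Lemma 4.2, with $K$ so large that $r^K\le\epsilon_\lambda$, gives
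$$|c(y)|\le C\epsilon_\lambda\quad\text{for all }y\text{ near }0. \tag{6}$$

**Step 5: conclusion.** Put $b_\xi(y)=\langle h(x_0+\cdot,y)\rangle$. By the definition of $\Gamma$,
$$\partial_yb_\xi=\partial_uS(\Psi(x_0,y))\cdot b_\xi+c(y).$$
Since $h(x,0)=x$ and $\rho|\xi|\ge\lambda^\kappa/2$, we have $b_\xi(0)=O(\lambda^{-K})$ for every $K$. Grönwall's inequality along rays and (6) give $|b_\xi(y)|\le C\epsilon_\lambda$.

Cut off $h(\cdot,y)$ outside a fixed neighbourhood of the points $x_0$ under consideration. Let $\Delta_\lambda$ act in $x$, with multiplier $\psi(\xi/\lambda)$. Its kernel decays rapidly beyond the scale $1/\lambda$. So inserting $\chi((x-x_0)/\rho)$ in the convolution changes its value at $x_0$ by $O(\lambda^{-K})$, for every $K$. Fourier inversion now gives
$$\Delta_\lambda h(x_0,y)=(2\pi)^{-n}\rho^n\int\psi(\xi/\lambda)\,b_\xi(y)\,d\xi+O(\lambda^{-K}).$$
Consequently
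$$|\Delta_\lambda h(x_0,y)|\le C(\lambda\rho)^n\epsilon_\lambda=C\lambda^{-(\theta+1)+\kappa(n+\theta+3/2)}\le C\lambda^{-\theta-1/2}.$$

So near the origin $h$ is uniformly $C^s$ in $x$, for every $s<\theta+\frac12$. By Lemma 4.1, $h$ and $\partial_yh$ are jointly $C^s$ for all such $s$. The same is then true of $S=(\partial_yh)\circ\Psi^{-1}$. This is the required contradiction. ∎

## 5. There is no intermediate foliation

In this section the flow is exact Hamiltonian, and no differentiability of $H$ is assumed.

Let $m$ be the invariant volume form defined by $i_Xm=\omega^n$. Orient $M$ by $m$, and scale $\alpha$ so that $\int m=1$. Any continuous invariant 2-form vanishes on $H$, because the flow preserves $X$ and contracts $E^s$. In particular $\omega|_H=0$.

**Lemma 5.1.** *Let $\beta$ be a $C^1$ one-form with $d\beta|_H=0$ and $\int\beta(X)\,m\ne0$. Then $(d\beta)^n$ is not identically zero.*

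Note that $d\beta$ need not be invariant.

*Proof.* For $0\le j\le n$, define a continuous vector field $Z_j$ by $i_{Z_j}m=(d\beta)^j\wedge\omega^{n-j}$. For every 1-form $\gamma$,
$$\gamma(Z_j)\,m=\gamma\wedge(d\beta)^j\wedge\omega^{n-j}. \tag{7}$$

Both $d\beta$ and $\omega$ lie in the ideal generated by the annihilator of $H$, which has rank $n$. If $\gamma$ annihilates $H$, the right side of (7) has $n+1$ factors in this ideal, so it vanishes. Hence $Z_j\in H$. Write
$$Z_j=w_jX+Z_j^s,\quad Z_j^s\in E^s,\qquad s_j=\int w_j\,m.$$
Since $Z_0=X$, we have $s_0=1$.

By (7) and Stokes' theorem, $\int du(Z_j)\,m=0$ for every $C^1$ function $u$. Here and below, Stokes' theorem is justified by approximating $\beta$ and $u$ in $C^1$ by smooth objects.

Let $\gamma$ be a $C^1$ one-form with $d\gamma|_H=0$. By Cartan's formula, $\varphi_t^*\gamma-\gamma$ agrees on $H$ with the differential of $\int_0^t\gamma(X)\circ\varphi_s\,ds$. Therefore, for every $t$,
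$$\int\gamma(Z_j)\,m=\int(\varphi_t^*\gamma)(Z_j)\,m=\int w_j\,\bigl(\gamma(X)\circ\varphi_t\bigr)\,m+\int\gamma(D\varphi_tZ_j^s)\,m.$$
The last term tends to zero as $t\to+\infty$. Averaging over $t\in[0,T]$, letting $T\to\infty$ and using ergodicity, we obtain
$$\int\gamma(Z_j)\,m=s_j\int\gamma(X)\,m. \tag{8}$$

For $j<n$, Stokes' theorem applied to $\alpha\wedge\beta\wedge(d\beta)^j\wedge\omega^{n-j-1}$ gives
$$\int\beta(Z_j)\,m=\int\alpha(Z_{j+1})\,m.$$
Apply (8) to $\gamma=\beta$ and to $\gamma=\alpha$. The result is
$$s_j\int\beta(X)\,m=s_{j+1}\int\alpha(X)\,m.$$
So $s_j\ne0$ implies $s_{j+1}\ne0$. Hence $s_n\neq0$, and $Z_n$ is not identically zero. ∎

**Proof of Theorem 5.** Suppose there is an intermediate foliation, with tangent bundle $G\supset H$ and codimension $q$. Take a finite open cover $(O_i)$, defining $C^2$ submersions $\pi_i:O_i\to\mathbb R^q$, and a smooth subordinate partition of unity $(\chi_i)$.

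Let $\nu_i$ be the density on $TM/G$ obtained by pulling back Lebesgue measure by $\pi_i$. On overlaps, $\nu_i=e^{\ell_{ij}}\nu_j$. Each $\ell_{ij}$ is $C^1$ and is locally a function of $\pi_j$, so $d\ell_{ij}$ annihilates $G$. Also $\ell_{ij}+\ell_{jl}=\ell_{il}$. On $O_i$, put
$$\beta=\sum_j\ell_{ij}\,d\chi_j,\qquad \nu=\exp\Bigl(-\sum_j\chi_j\ell_{ij}\Bigr)\nu_i .$$
By the cocycle identity, neither expression depends on $i$. Thus $\beta$ is a global $C^1$ one-form, and $\nu$ is a positive density on $TM/G$.

The form $d\beta=\sum_jd\ell_{ij}\wedge d\chi_j$ lies in the ideal generated by the annihilator of $G$. Hence $d\beta|_H=0$ and $(d\beta)^{q+1}=0$. Since $q<n$, we get $(d\beta)^n=0$.

On the other hand, $X\in G$, so the flow preserves $G$ and locally preserves each $\nu_i$. It follows that
$$\varphi_t^*\nu=\exp\Bigl(-\int_0^t\beta(X)\circ\varphi_s\,ds\Bigr)\nu.$$
The bundle $TM/G$ is a nonzero invariant quotient of $N\cong E^u$, so it is uniformly expanded. Thus $\varphi_t^*\nu>\nu$ for large $t$, which gives $\int\beta(X)\,m<0$. This contradicts Lemma 5.1. ∎

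This completes the proof of Theorem 1.

## 6. Classification

**Proof of Theorem 2.** Apply Theorem 1 to the flow and to its time reversal. In both parts of the theorem, this shows that $H$ and $H^u=\mathbb RX\oplus E^u$ are smooth.

(1) The bundles $E^s=H\cap\ker\alpha$ and $E^u=H^u\cap\ker\alpha$ are smooth, so [BFL] applies.

(2) We construct a contact time change, using Kanai's connection [Ka]. Holonomy defines a partial connection on $N=TM/H$ along $H$, and one on $TM/H^u$ along $H^u$. The form $\omega$ makes these two bundles dual, so $N$ also has a partial connection along $H^u$. Along $X$, both partial connections on $N$ are the Lie derivative. Together they define a smooth flow-invariant connection $\nabla$ on $N$.

Take a smooth positive density $\nu_0$ on $N$, and put $\nu=\int_0^T\varphi_t^*\nu_0\,dt$. For large $T$,
$$\mathcal L_X\nu=\varphi_T^*\nu_0-\nu_0>0.$$
Write $\nabla\nu=\beta\otimes\nu$. Then $\beta(X)>0$, and the curvature $d\beta$ is invariant. So $d\beta$ vanishes on $H$ and on $H^u$, and in particular $i_Xd\beta=0$.

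Hence $(d\beta)^n=c\,\omega^n$ for an invariant smooth function $c$. This function is constant by ergodicity, and nonzero by Lemma 5.1. Therefore $\beta$ is a contact form with Reeb field $X/\beta(X)$. Its Reeb flow is Anosov, with smooth strong bundles $H\cap\ker\beta$ and $H^u\cap\ker\beta$. Apply [BFL] to this flow. ∎

**Proof of Corollary 3.** The flip $v\mapsto-v$ exchanges $E^s$ and $E^u$, so Theorem 2(1) applies to the unit tangent bundle $SQ$. Since $\dim Q\geq3$, we have $\pi_1(SQ)=\pi_1(Q)$. After replacing $Q$ by a finite cover, the flow $\psi_t$ of $X/(1+\eta(X))$ is therefore smoothly conjugate to the geodesic flow of a closed negatively curved locally symmetric manifold $V$.

Let $\gamma$ be a closed orbit of $\varphi_t$, of length $\ell$. It and its reverse represent inverse conjugacy classes, so their $\psi$-periods are $\ell+\int_\gamma\eta$ and $\ell-\int_\gamma\eta$. Closed geodesics of $V$ in inverse classes have equal lengths. Hence $\int_\gamma\eta=0$.

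Every nontrivial free homotopy class of $Q$ contains a closed geodesic, so $\eta=du$ for a smooth function $u$. The diffeomorphism $z\mapsto\psi_{-u(z)}(z)$ conjugates $\varphi_t$ to $\psi_t$. This proves the first assertion.

For the second, we use the theorem of Besson, Courtois and Gallot [BCG] (see [Ru] for the Cayley case). It states that a closed Riemannian manifold of dimension at least three, whose geodesic flow is $C^1$ conjugate to that of a closed negatively curved locally symmetric manifold, is isometric to that manifold. ∎
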